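# The existence of cohomological localizations is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is consistent with ZFC that a countable CW complex, and its suspension spectrum, have no localization with respect to a certain cohomology theory. If V = L, all cohomological localizations exist. We also prove in ZFC that spectra have a proper class of cohomological Bousfield classes. This disproves conjectures of Hovey and of Hovey–Palmieri.

## 0. Introduction

Let $E$ be a spectrum. Its *cohomological Bousfield class* is $\langle E\rangle^*=\{X:E^*X=0\}$. An *$E^*$-localization* of a space or spectrum $X$ is an $E^*$-isomorphism $X\to L$ with $L$ *local*: every $E^*$-isomorphism $X_1\to X_2$ induces a bijection $[X_2,L]\to[X_1,L]$.

**Previous results.** Bousfield constructed all homological localizations [B1, B2]. The existence of all cohomological localizations has been known only under large cardinal axioms. It follows from Vopěnka's principle (Casacuberta–Scevenels–Smith [CSS]), from a proper class of supercompact cardinals (Bagaria–Casacuberta–Mathias–Rosický [BCMR]), and from the weak Vopěnka principle (Casacuberta–Gutiérrez [CG]). Whether ZFC suffices has remained open; see the survey [C].

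Ohkawa proved that the homological Bousfield classes form a set [O]. Hovey conjectured that every cohomological class is homological [H, Conjecture 1.2]. Hovey and Palmieri conjectured the same for every localizing subcategory [HP, Conjecture 9.1]. Counterexamples are known in other categories [St, BCHSZ]. For spectra, [BCHSZ, §2] (August 2026) lists as open both conjectures, the existence problem, and the question whether the cohomological classes form a set.

**New results.**

**Theorem A (ZFC).** There is a proper class of cohomological Bousfield classes of spectra. Hence there is a proper class of localizing subcategories, and both conjectures are false.

**Theorem B.** If ZFC is consistent, then so is ZFC with the following statement: there are a countable spectrum $E$ and a countable CW complex $K$ such that neither $K$ nor $\Sigma^\infty K$ has an $E^*$-localization.

**Theorem C.** If V = L, then every space and every spectrum has an $E^*$-localization, for every $E$.

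Thus the existence problem is independent of ZFC, with no large cardinal hypothesis on either side. In the model of Theorem B, the localizing subcategory $\langle E\rangle^*$ is not coreflective. So ZFC cannot give a positive answer to the title question of [CGR].

**Method and credits.** One motivation is the work of Blanc and Ghosh [BG]. They resolve a spectrum by fibres of maps into test objects, keeping the resolution small by bounding the sizes of images. In §1 we prescribe function spectra, which places quiver representations inside spectra. In §3 we build a long resolution by fibres, in the style of Dror–Dwyer [DD], and show that the analogous bound on images can fail.

The forcing in §§4–6 is a variant of Shelah's ladder uniformization. It is inspired by [Sh] and by Eklof–Shelah's theorem on Whitehead precovers [ES].

**Quoted results.** Besides standard material, Theorems A and B use the following.

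- **Lee** (see [Y, Corollary 1.4.1]). A simply connected space with finitely many nonzero homotopy groups, all finite, has zero reduced stable cohomotopy in every degree.
- **Göbel–May** [GM]. Over any field there are vector spaces of arbitrarily large dimension with four subspaces such that only scalar endomorphisms preserve all four.
- **Jensen** (see [EM, Chapter VI]). In L, every regular uncountable cardinal that is not weakly compact has a non-reflecting stationary subset which consists of ordinals of cofinality $\omega$ and carries a $\diamondsuit$-sequence.

Throughout, $k=\mathbb F_2$ and $H=Hk$. The proof of Theorem A works equally at any prime. We work in the ∞-category of spectra, with smash product $\otimes$ and function spectra $F(-,-)$. "Almost all" means all but finitely many, and $=^*$ means equality in almost all terms. We write $V\perp V'$ if $\operatorname{Hom}(V,V')=\operatorname{Ext}^1(V,V')=0$.

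## 1. Quiver representations inside spectra

Call a pointed CW complex *small* if it is finite, 3-connected, and its reduced homology is a finite 2-group. Write $Cf$ for the mapping cone of $f$.

**Lemma 1.1.** Let $f:K\to B$ be a map of small spaces, $T$ a finite spectrum, $m\in\mathbb Z$ and $n\ge4$. Then $f$ factors as $K\to K'\xrightarrow{f'}B$, where $K'$ is small, $K\to K'$ is an $n$-connected inclusion, and $T^m(Cf')\to T^m(Cf)$ is zero.

*Proof.* The homotopy groups of the fibre of $f$ are finite 2-groups. So each of their elements extends over a mod $2^s$ Moore space for some $s$. By attaching finitely many cones on Moore spaces at each step, kill successively $\pi_n,\pi_{n+1},\dots$ of the fibre. This gives maps $f_l:K_l\to B$ with $K_l$ small.

The fibre of the colimit $f_\infty$ satisfies the hypothesis of Lee's theorem, so $T^*(Cf_\infty)=0$. By the Milnor sequence, $\lim_lT^m(Cf_l)=0$. These groups are finite, so one of them maps to zero in $T^m(Cf)$. ∎

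Call a spectrum *flat* if it is connective and its mod 2 homology lies in degree 0. A flat spectrum receives a mod 2 equivalence from a wedge of 0-spheres.

Let $Q$ be a finite quiver whose underlying graph is a tree, and in which every vertex is a source or a sink. The letter $e$ denotes sources and $a$ denotes sinks. Let $A^0$ be the $Q$-diagram of Moore spaces $A^0_e=M(\mathbb Z/2,4)$ and $A^0_a=M(\mathbb Z/2,5)$, with constant maps. We often suppress $\Sigma^\infty$.

**Lemma 1.2.** There are $Q$-diagrams $A^0\subset A^1\subset\cdots$ of small spaces whose union $A$ has finite type, with $A^0\to A$ 10-connected, such that $F(\Phi,\Psi\otimes Z)=0$ for every flat $Z$ and each of these pairs $(\Phi,\Psi)$:

1. $(A_i,A_j)$, where $i\ne j$ and there is no arrow $i\to j$;
2. $(A_e,Cu)$, where $u:A_e\to A_a$ is an arrow;
3. $(Cu,A_a)$, for the same arrows.

*Proof.* List the tasks $(\Phi,\Psi,m)$, with $m\in\mathbb Z$, so that each occurs infinitely often. Write $\Phi^l,\Psi^l$ for the values at $A^l$. At stage $l$, apply Lemma 1.1 with $T=\Psi^l$. Apply it to $A_i^l\to *$ in case 1, to $A_e^l\to *$ in case 2, and to $u$ in case 3. Replace the source of this map by $K'$. Push out along all arrows leaving that vertex, except $u$ in case 3.

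In each case $\Psi^l\simeq\Psi^{l+1}$, and we can arrange that
$$[\Phi^{l+1},\Sigma^m\Psi^{l+1}]\to[\Phi^l,\Sigma^m\Psi^{l+1}]$$
is zero. Choose the connectivities to be at least 10 and to tend to infinity. Let them grow so fast that $[\Phi^{l+1},\Sigma^m\Psi^{l+1}]\to[\Phi^{l+1},\Sigma^m\Psi]$ is onto.

Then each tower $\{[\Phi^l,\Sigma^m\Psi]\}_l$ is pro-zero. Since $\Phi^l$ is finite, this remains true when $\Psi$ is replaced by any wedge of copies of $\Psi$. As $\Psi$ is 2-power torsion, $\Psi\otimes Z$ is such a wedge. The Milnor sequence finishes the proof. ∎

For a $Q$-diagram $Z$ of spectra, define
$$YZ=\operatorname{cofib}\Big(\bigoplus_eA_e\otimes Z_e\longrightarrow\bigoplus_aA_a\otimes Z_a\Big).$$
This is an exact functor. Call $Z$ flat if every $Z_i$ is flat, and put $\bar Z=H_0(Z;k)$.

Every $k$-representation $V$ of $Q$ has a flat *lift* $\tilde V$. To obtain it, choose bases and read the matrices of $V$ as 0–1 matrices between wedges of spheres. For $U\subset V$, any such lift of $U$ extends to one of $V$, with cofibre a lift of $V/U$.

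The function spectrum of diagrams is
$$F_Q(Z,Z')=\operatorname{fib}\Big(\prod_iF(Z_i,Z_i')\to\prod_{e\to a}F(Z_e,Z_a')\Big).$$
The analogous two-term complex computes Hom and Ext¹ of representations, and higher Ext groups vanish. So for flat $Z,Z'$, the only homotopy groups of $F_Q(Z,H\otimes Z')$ are
$$\pi_0=\operatorname{Hom}(\bar Z,\bar Z'),\qquad \pi_{-1}=\operatorname{Ext}^1(\bar Z,\bar Z').\tag{1}$$

**Proposition 1.3.** Let $Z,Z'$ be flat.

(a) There is a natural isomorphism $\pi_5YZ\cong\bigoplus_i\bar Z_i$.

(b) If $\bar Z\perp\bar Z'$, then $F(YZ,YZ')=0$.

*Proof.* (a) Replacing $A$ by $A^0$ does not change $\pi_5$, and turns $YZ$ into $\bigoplus_i\Sigma^5Z_i/2$.

(b) Expand both cofibres and discard the terms that vanish by Lemma 1.2(1). This shows that $F(YZ,YZ')$ is the fibre of
$$\prod_iF\big(Z_i,F(A_i,A_i\otimes Z'_i)\big)\to\prod_{e\to a}F\big(Z_e,F(A_e,A_a\otimes Z'_a)\big).$$
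For a flat spectrum $C$, parts 2 and 3 of Lemma 1.2 give natural equivalences
$$F(A_e,A_e\otimes C)\xrightarrow{u_*}F(A_e,A_a\otimes C)\xleftarrow{u^*}F(A_a,A_a\otimes C).$$
Because $Q$ is a tree, these identify all the functors involved with the single functor $T(C)=F(A_o,A_o\otimes C)$, for a fixed vertex $o$. Hence $F(YZ,YZ')\simeq F_Q(Z,TZ')$.

Put $G_l=F(A_o^l,A_o)$. This spectrum is bounded below and its homotopy groups are finite 2-groups. We have
$$TZ'=\lim_l\lim_n\,(\tau_{\le n}G_l)\otimes Z'.$$
Each term is a finite extension of shifts of $H\otimes Z'$. Now apply (1). ∎

## 2. Proof of Theorem A

A *triple* $M$ consists of a $k[t]$-module $M_1$, a vector space $M_0$, and a linear map $\pi:M_1\to M_0$.

Let $Q$ have sources $1,2,3,4$, sinks $c,0$, an arrow from each source to $c$, and an arrow $1\to0$. A triple gives a representation with $M_1$ at each source, $M_1^2$ at $c$, and $M_0$ at $0$. The maps are $(1,0)$, $(0,1)$, $(1,1)$, $(1,t)$ and $\pi$.

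This identifies triples with the representations in which $V_i\oplus V_j\to V_c$ is invertible for $ij=12,13,23,24$. That subcategory is closed under limits, colimits and extensions. In particular, Hom and Ext¹ of triples may be computed over $Q$.

In this section only, enlarge $Q$ by five more sources mapping to $0$. Consider triples equipped with five linear maps into $M_0$. Call such an object *separated* if these five maps and the map $z\mapsto(\pi t^nz)_{n<\omega}$ are injective. Separated objects are closed under extensions and unions of chains. A morphism into a separated object is determined by its component at $0$.

Fix an infinite dimension $\lambda$ supplied by Göbel–May. Define $G=\bigoplus_nG^n$ as follows. The space $G^0$ has dimension $\lambda$, and $G^{n+1}$ has a basis $(e_s)$ indexed by $s\in\prod_{m<n}G^{\le m}$. Then $\dim G=\lambda$.

Let $V_0=G$. Let $V_1$ be the free $k[t]$-module on all $\eta\in\prod_nG^{\le n}$, and set
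$$\pi(t^n\eta)=e_{\eta|n}+\eta_n.$$
If $0\ne z\in V_1$ has degree $r$ in $t$, then $\pi t^nz$ has a nonzero component in $G^{n+r+1}$ for large $n$. Equip $G$ with four Göbel–May subspaces and a line $\ell$. We obtain separated objects $V^\ell$ with
$$\operatorname{End}(V^\ell)=k,\qquad\operatorname{Hom}(V^\ell,V^{\ell'})=0\quad(\ell\neq\ell').$$

**Lemma 2.1.** If $\ell\ne\ell'$, there is $U\supset V^{\ell'}$ with $V^\ell\perp U$.

*Proof.* Write $V=V^\ell$. Build a continuous chain starting from $U^0=V^{\ell'}$, using the universal extensions
$$0\to U^\alpha\to U^{\alpha+1}\to V^{(B)}\to0,$$
where $B$ is a basis of $\operatorname{Ext}^1(V,U^\alpha)$. Since $\operatorname{End}V=k$, we have $\operatorname{Hom}(V,V^{(B)})=k^{(B)}$, and the connecting map is bijective. So each step preserves $\operatorname{Hom}(V,-)=0$ and induces zero on $\operatorname{Ext}^1(V,-)$.

Let $\rho$ be a limit ordinal, assume that Hom vanishes at all earlier stages, and let $h:V\to U^\rho$. For $v\in G$, let $|v|$ be the least $\alpha$ with $h(v)\in U^\alpha$.

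Suppose these ordinals are unbounded in $\rho$. We construct $\eta$ such that the sequence $|\pi t^n\eta|$ has no largest term. Given a finite part of $\eta$, choose $v$ with $|v|$ above all terms so far. Append zeros until reaching an index $n$ with $v\in G^{\le n}$. One of the choices $\eta_n=0$ and $\eta_n=v$ gives $|\pi t^n\eta|\ge|v|$. Repeat.

Let $\beta$ be least with $h(\eta)\in U^\beta$. It bounds the sequence, and it is zero or a successor. In the successor case it is attained, because $U^\beta/U^{\beta-1}$ is separated. So the sequence has a largest term, a contradiction.

Hence $h(G)\subset U^\beta$ for some $\beta<\rho$. Since $U^\rho/U^\beta$ is separated, $h$ lands in $U^\beta$ and is zero.

Take $U=U^\rho$ with $\rho$ regular and larger than $|V|$. The two-term complex shows that $\operatorname{Ext}^1(V,-)$ commutes with this union, so $\operatorname{Ext}^1(V,U)=0$. ∎

Fix lifts $\tilde V^\ell$. Given $\ell\ne\ell'$, take $U$ from Lemma 2.1, and a lift $\tilde U$ extending $\tilde V^{\ell'}$. By Proposition 1.3(b), the class $\langle Y\tilde U\rangle^*$ contains $Y\tilde V^\ell$. By Proposition 1.3(a), it does not contain $Y\tilde V^{\ell'}$.

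So cohomological classes distinguish $\lambda$ spectra pairwise. A set of $\mu$ classes can distinguish at most $2^\mu$ spectra, and $\lambda$ is arbitrarily large. This proves the first assertion of Theorem A. The conjectures then fail by Ohkawa's theorem. ∎

## 3. A principle that obstructs localization

A *ladder* at a limit ordinal $\delta$ consists of a finite *base* $v_\delta$ and nonempty finite *rungs* $a_{\delta,n}$. These are sets of ordinals with
$$v_\delta<a_{\delta,0}<a_{\delta,1}<\cdots,$$
whose union $a_\delta$ is cofinal in $\delta$. A *tail* is the union of all rungs from some index on. A *ladder system on $\kappa$* has one ladder at each point of a set $S\subset\kappa$. Distinct ladders have finite intersection.

For a function $h$ from $a_\delta$ to a vector space $M$, put
$$d_\delta h=\Big(\sum_{\xi\in v_\delta\cup a_{\delta,n}}h(\xi)\Big)_{n<\omega}\in M^\omega.$$

Call $D\subset M^\omega$ *predictable* if for each linear $\psi:M\to k$ there is a function $\varphi:M^{<\omega}\to k$ such that every $w\in D$ satisfies $\psi(w_n)=\varphi(w|n)$ for almost all $n$. Call $D$ *obstructing* if, for every finite-dimensional $M'\subset M$, the image of $D$ in $(M/M')^\omega$ is predictable and does not contain $0$.

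**Principle U.** For every cardinal $\mu$ there is a ladder system on some $\kappa$ such that:

- **(U1)** The map $d=(d_\delta):k^\kappa\to(k^\omega/k^{(\omega)})^S$ is bijective.
- **(U2)** If $|M^\omega|<\mu$ and $D\subset M^\omega$ is obstructing, then no $h:\kappa\to M$ has $d_\delta h\in D$ for all $\delta\in S$.

Let $W$ be the triple with $W_1=k^{(\omega)}$, $t$ the left shift, $W_0=k$, and $\pi(w)=w_0$. Let $X$ be the triple with $X_1=0$ and $X_0=k^{(\omega)}$. Using the six-vertex quiver $Q$, define
$$E=Y\tilde W,\qquad K=\bigvee_\omega\Sigma A_0.$$
Both are countable, and $\Sigma^\infty K=\Sigma Y\tilde X$.

**Theorem 3.1.** Under Principle U, neither $K$ nor $\Sigma^\infty K$ has an $E^*$-localization.

Call a triple $V$ *acyclic* if $V\perp W$.

**Lemma 3.2.** Assume U. If $\operatorname{Ext}^1(M,W)=0$ and $M_0$ is infinite-dimensional, then $\operatorname{Ext}^1(V,M)\ne0$ for some acyclic $V$.

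*Proof.* Put $D=\{(\pi t^nz)_n:z\in M_1\}$. A functional $\psi\in M_0^*$ defines an extension of $M$ by $W$: take the direct sum, with structure map $(z,w)\mapsto(\pi z,w_0+\psi\pi tz)$. A splitting gives a $k[t]$-linear $f:M_1\to W_1$ and $s\in M_0^*$ with $s\pi z=(fz)_0+\psi\pi tz$. Substitute $t^nz$ for $z$, and make these choices for a basis of $M_0^*$. We get a linear operator $\sigma$ on $M_0^*$ such that, for all $\psi$ and all $w\in D$,
$$(\sigma\psi)(w_n)=\psi(w_{n+1})\quad\text{for almost all }n.\tag{2}$$

Let $M'\subset M_0$ be finite-dimensional and let $\psi$ vanish on $M'$. By linear dependence, some $s=\sum_{r=1}^Rc_r\sigma^r\psi$ with $c_R=1$ vanishes on $M'$. For $w\in D$ and large $n$, we then have $\sum_rc_r\psi(w_{n+r})=s(w_n)$. So $D$ is predictable modulo $M'$, and so is each translate of $D$.

Choose a subspace $\Psi\subset M_0^*$ of countably infinite dimension. List its nonzero elements as $\psi_n$, each infinitely often. Recursively choose $m\in M_0^\omega$ with $\psi_n(m_{n+1})\ne(\sigma\psi_n)(m_n)$. For any finite-dimensional $M'$, there is a nonzero $\psi\in\Psi$ such that both $\psi$ and $\sigma\psi$ vanish on $M'$. By (2), $m\notin D+(M')^\omega$. Thus $m+D$ is obstructing.

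Take a ladder system from U with $\mu>|M_0^\omega|$. Let $V_1=k[t]^{(S)}$ and $V_0=k^{(\kappa)}$, and let $\pi(t^n\delta)$ be the characteristic vector of $v_\delta\cup a_{\delta,n}$. For any triple $N$, the groups $\operatorname{Hom}(V,N)$ and $\operatorname{Ext}^1(V,N)$ are the kernel and cokernel of
$$N_0^\kappa\times N_1^S\to(N_0^\omega)^S,\qquad(h,z)\mapsto\big(d_\delta h-(\pi t^nz_\delta)_n\big)_\delta.$$
This follows by resolving $V$ by sums of the projective triples $(0\to k)$ and $(k[t]\xrightarrow{=}k[t])$. So (U1) says that $V$ is acyclic. By (U2), the constant family $m$ is nonzero in $\operatorname{Ext}^1(V,M)$. ∎

Vanishing of $\operatorname{Ext}^1(-,W)$ passes to subobjects, and vanishing of $\operatorname{Hom}(-,W)$ passes to quotients. Hence the image, kernel and cokernel of a map of acyclic triples are acyclic. By Eklof's lemma, acyclic triples are also closed under transfinite extensions.

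An *envelope* is a triple $M\supset X$ with $M/X$ acyclic. Since $X$ is projective, an envelope satisfies $\operatorname{Ext}^1(M,W)=0$. Let $\tau M$ be the sum of all subobjects having no nonzero map to $W$. It is the largest acyclic subobject of the envelope $M$. Call $M$ *reduced* if $\tau M=0$. The envelope $X$ is reduced.

**Lemma 3.3.** Under U there are arbitrarily large reduced envelopes.

*Proof.* Suppose $M\subset M'$ are envelopes and $M$ is reduced. Then $M'/M$ is acyclic, and so is the kernel $M\cap\tau M'$ of $\tau M'\to M'/M$. Hence $M\cap\tau M'=0$. It follows that the union of a continuous chain of reduced envelopes is a reduced envelope.

Given a reduced envelope $M$, Lemma 3.2 supplies a non-split inclusion $M\subset M'$ with acyclic quotient. Then $M'/\tau M'$ is a reduced envelope containing $M$. It contains $M$ properly, since otherwise the inclusion would split. Iterate transfinitely. ∎

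**Lemma 3.4.** For each reduced envelope $M$ and lift $\tilde M$, there is a map from $Y\tilde M$ to an $E^*$-local spectrum that is injective on $\pi_5$.

*Proof.* We begin with two observations.

First, let $\hat W$ be the 2-completion of $\tilde W$. It is flat, and $Y\hat W=E$. For flat $Z$, each $F(Z_i,\hat W_j)$ is a product of copies of $\hat W_j$. The functor $H\otimes-$ preserves products of connective spectra. So $F_Q(Z,\hat W)$ is 2-complete and $(-1)$-connective, with mod 2 homology given by (1). By the Hurewicz theorem:

- $\pi_{-1}F_Q(Z,\hat W)\to\operatorname{Ext}^1(\bar Z,W)$ is onto.
- If this Ext group vanishes, then $\pi_{-1}=0$ and $\pi_0\to\operatorname{Hom}(\bar Z,W)$ is onto.

Second, consider an ordinal-indexed inverse tower of spectra that starts at $0$, is continuous at limits, and has connective successive fibres. Its terms are connective, since nullhomotopies of maps from negative spheres can be lifted recursively.

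Tensoring such a tower with a bounded-below spectrum $G$ of finite type preserves continuity. To see this, induct on the limit ordinal, for all $G$ at once. The comparison map is an equivalence for a finite skeleton $G^{(n)}$. For $G/G^{(n)}$, both sides are $n$-connective by the preceding paragraph and the induction hypothesis. Let $n\to\infty$.

Now we build such a tower of flat diagrams $Z^\alpha$ under $\tilde M$, with each $\bar Z^\alpha$ a triple. Suppose that $J=\ker(M\to\bar Z^\alpha)$ is nonzero. As $M$ is reduced, there is a nonzero $\chi:J\to W$. Pushing out along $\chi$ gives an extension of $M/J$ by $W$. Since Ext² vanishes, it is restricted from an extension $N$ of $\bar Z^\alpha$ by $W$. We obtain a lift $M\to N$ with kernel $\ker\chi\subsetneq J$.

Realize $N$ as the homology of $Z^{\alpha+1}=\operatorname{fib}(Z^\alpha\to\Sigma\hat W)$. Since $\operatorname{Ext}^1(M,W)=0$, the map from $\tilde M$ lifts to $Z^{\alpha+1}$. We can adjust the lift by a map to $\hat W$ so that it induces the chosen map $M\to N$.

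At limit ordinals take limits. By the second observation, both $H\otimes-$ and $Y$ preserve these limits. In particular flatness persists.

The kernels decrease strictly, so eventually $M\to\bar Z^\alpha$ is injective. The spectrum $YZ^\alpha$ is built from $E$ by extensions and limits, so it is local. Apply Proposition 1.3(a). ∎

*Proof of Theorem 3.1.* Let $M$ be a reduced envelope, with a lift $\tilde M\supset\tilde X$. After one suspension, the finite sums in the map defining $Y\tilde M$ can be formed in spaces. So $\Sigma Y\tilde X\to\Sigma Y\tilde M$ is the stabilization of a map of spaces $K\to K_M$. It is an $E^*$-isomorphism by Proposition 1.3(b).

Suppose $K\to L$ is an $E^*$-localization. It extends to a map $K_M\to L$, which is again an $E^*$-isomorphism. The suspension of the map in Lemma 3.4 therefore factors through $\Sigma^\infty L$. Hence $|\pi_6\Sigma^\infty L|\ge|M|$ for every reduced envelope $M$, contradicting Lemma 3.3. The same argument applies to a localization of $\Sigma^\infty K$. ∎

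For Theorem B it remains to prove that U is consistent.

## 4. Iterated uniformization

For a regular cardinal $\lambda$, a *guessing family* is a set $\mathcal B$ of increasing $\omega$-sequences in $\lambda$ such that:

- **(B1)** For every $c:\lambda^{<\omega}\to k$ there is $b\in\mathcal B$ such that $b(n)$ has parity $c(b|n)$ for all $n$.
- **(B2)** For each $\alpha<\lambda$, the members of $\mathcal B$ bounded by $\alpha$ admit integers $n_b$ such that $b|n\ne b'|n$ whenever $b\ne b'$ and $n\ge n_b,n_{b'}$.

For $\lambda=\omega$ we use $\mathcal B=\prod_n\{2n,2n+1\}$.

In §§4–5 we assume the following. The cardinal $\theta=\theta^{<\theta}$ exceeds $2^{\aleph_0}$, and GCH holds from $\theta$ upwards. Each regular $\lambda<\theta$ has a guessing family of size $<\theta$. On $\kappa=\theta^{++}$ there is a ladder system satisfying:

- **(L1)** The ladders below any $\beta<\kappa$ have pairwise disjoint tails.
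- **(L2)** Let $v\subset\kappa$ be finite, and let $t_0<t_1<\cdots$ be a $\kappa$-sequence of nonempty finite subsets of $\kappa$. Then some ladder has base $v$ and all its rungs among the $t_\zeta$.

A *colouring* is a function $y:S\to k^\omega$. A *solution* of $y$ is an $x\in k^\kappa$ with $d_\delta x=^*y(\delta)$ for all $\delta\in S$.

For a partial function $p:\gamma\times\kappa\to k$, write $p_i$ for row $i$. Write $p|i$ for the rows below $i$, and $p{\restriction}R$ for the restriction to a set $R$.

An *iteration* is defined recursively from $\mathbb P_i$-names $\dot y_i$ for colourings with values in the ground model's $k^\omega$. A condition of $\mathbb P_\gamma$ is a partial function $p:\gamma\times\kappa\to k$ of size $<\theta$. For each $i<\gamma$ we require that $p|i\in\mathbb P_i$, and that each $\delta\in S$ satisfies one of the following:

- $a_\delta\cap\operatorname{dom}p_i$ is finite;
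- $a_\delta\subset\operatorname{dom}p_i$ and $p|i\Vdash d_\delta p_i=^*\dot y_i(\delta)$.

Stronger conditions are larger functions.

Fix a large $H(\chi)$ with a well-order. An elementary submodel is *suitable* if it has size $<\kappa$, is closed under sequences of length $<\theta$, and contains the ladder system and the iteration. A ladder that meets a suitable model infinitely belongs to it, and is then a subset of it.

A suitable $N$ is *full* if $\theta^+\subset N$. In that case $N\cap\kappa$ is an ordinal, and each element of $N$ of size $<\kappa$ is a subset of $N$. Our cardinal arithmetic supplies suitable models of size $\theta$, and full models containing any given $\theta^+$ elements.

**Lemma 4.1.**

1. If two conditions agree on their common domain, their union is a condition. Adding finitely many values to a condition gives a condition.
2. $\mathbb P_\gamma$ is $\theta^+$-cc, and each $\mathbb P_i$ is a complete suborder. The generic row $\dot x_i$ solves $\dot y_i$.
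3. If $N$ is suitable, then $p{\restriction}N$ is a condition. It forces every statement with parameters in $N$ that $p$ forces.

*Proof.* Part 1 follows by induction on $\gamma$. It gives completeness of $\mathbb P_i$ and, with the Δ-system lemma, the chain condition. To add a ladder to row $i$, first decide $\dot y_i(\delta)$ and then fill in the ladder. This adds only finitely many points to any other ladder. So $\dot x_i$ is a solution.

For part 3, suppose inductively that $q=(p|i){\restriction}N$ is a condition, where $i\in N$. Every extension of $q$ in $N\cap\mathbb P_i$ is compatible with $p|i$, by part 1. By elementarity, $q$ therefore forces every statement with parameters in $N$ that $p|i$ forces. This includes the required equation for any ladder that meets row $i$ of $p{\restriction}N$ infinitely, so the induction continues. ∎

We will need to extend many partly identified conditions simultaneously. Fix a suitable $N^*$ and a nonempty set $\Omega$ of size $<\theta$. For the rest of this section, all rows, points and ladders belong to $N^*$.

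Suppose each $(i,\xi)$ carries an equivalence relation $\sim_{i,\xi}$ on $\Omega$. Let $\Xi_i$ be the set of pairs $(\xi,[b]_{i,\xi})$. Each $b\in\Omega$ gives a *copy* of each ladder in $\Xi_i$. Call these relations a *gluing* if, for every $i$:

- **(G1)** The distinct copies of ladders in $\Xi_i$ have pairwise disjoint tails.
- **(G2)** If the $b$-copy and the $b'$-copy of the ladder at $\delta$ coincide, then there is a suitable $K\ni i,\delta$ such that $b\sim b'$ throughout $K\cap(i\times\kappa)$.

Fix tails as in (G1). By (L1), a singleton $\Omega$ always gives a gluing.

A *family* $P$ is a partial function $\coprod_i\Xi_i\to k$ of size $<\theta$. It pulls back to partial functions $P^b$ on $\gamma\times\kappa$. We use the following terms.

- The $b$-copy of $\delta$ in row $i$ is *settled* if it lies in the domain and some condition contained in $P^b|i$ forces $d_\delta P^b_i=^*\dot y_i(\delta)$. By (G2) and Lemma 4.1(3), this depends only on the copy.
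- A copy is *open* if only finitely many of its rungs lie entirely in the domain.
- $P$ is *admissible* if every copy is settled or open.
- $P$ is *tame* if every copy whose tail meets the domain is settled.

If $P$ is tame, then each $P^b$ is a condition, by induction on the rows. The union of a chain of fewer than $\theta$ tame families is tame.

**Lemma 4.2.** Every admissible family extends to a tame family $P$. Given fewer than $\theta$ pairs $(b,\mathcal D)$, with $\mathcal D\in N^*$ dense and open, we can also arrange that $P^b\in\mathcal D$ for each pair.

*Proof.* We prove both assertions for families supported below row $j$, by induction on $j$.

*The first assertion implies the second.* Given a tame $P$, choose $q\supset P^b$ in $\mathcal D\cap N^*$, and add its values along $b$. Consider a copy that was not settled and is now not open. It meets the $b$-copy of the same ladder infinitely, so it equals that copy by (G1). Since $q$ is a condition, the copy is now settled. Thus the new family is admissible. Extend it to a tame family and repeat, taking unions at limits.

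*Successor step, $j=i+1$.* We may assume $i\in N^*$. Let $C\subset\Xi_i$ be the smallest set that contains the domain in row $i$ and contains every copy whose tail it meets. By (G1), $|C|<\theta$. By induction, extend the lower rows to a tame family that decides $\dot y_i(\delta)$ at a representative of each of these copies.

For each unsettled copy among them, choose one undefined point in almost every rung of its tail. Give all other undefined points of $C$ the value $0$. Then define the chosen points, by recursion on their ordinal coordinate, to satisfy the equation of their rung. This is possible because the tails are disjoint and bases lie below rungs. The result is tame.

*Limit step.* Go through the nonempty rows $i$ of the original family in increasing order. The union of the extensions constructed so far is tame and supported below $i$. Adding the original row $i$ gives an admissible family, to which the successor step applies. There are fewer than $\theta$ steps, so the final union is tame. ∎

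Taking $\Omega$ to be a singleton shows that $\mathbb P_\gamma$ is $<\theta$-distributive.

## 5. The structure lemma

Fix an iteration, a vector space $M$ with $|M|<\theta$, and a name $\dot h$ for a function $\kappa\to M$.

Say that $\dot h$ has *depth $\le j$ below $p$* if there is a set $B$ of size $<\kappa$ with the following property. For each $\xi$, the conditions that decide $\dot h(\xi)$ and have domain in $(j\times\kappa)\cup B$ are predense below $p$. Every name has depth $\le\gamma$.

Let $N$ be a full model containing $p,\dot h,M$, and put $R_i=(i\times\kappa)\cup N$. By Lemma 4.1, restrictions of conditions to $R_i$ are conditions. We record two consequences.

**(D1)** Suppose a subset of $N$ witnesses depth $\le i$ below $p$. If $q\supset p$ decides $\dot h(\xi)$, then so does $q{\restriction}R_i$.

Indeed, a condition with domain in $R_i$ that is compatible with $q{\restriction}R_i$ is compatible with $q$.

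**(D2)** Suppose $\dot h$ does not have depth $\le i$ below $p$. Then there are $\xi\notin N$ and two extensions of $p$ that have the same restriction to $R_i$ and force different values of $\dot h(\xi)$.

Indeed, some $q\supset p$ decides some $\dot h(\xi)$ while $q{\restriction}R_i$ does not. Extend $q{\restriction}R_i$ to a condition $q'$ that forces another value. Take $q'$ and $q\cup(q'{\restriction}R_i)$. By Lemma 4.1(3), $\xi\notin N$.

**Lemma 5.1.** Let $D\subset M^\omega$ be predictable, and let $p$ force $d_\delta\dot h\in D$ for all $\delta\in S$. Suppose $\dot h$ has depth $\le j$ below $p$, where $j>0$, and has no smaller depth below any extension of $p$. Then $j=i+1$ for some $i$. Moreover, for some $z\in M$, the name $\dot h+\dot x_iz$ has depth $\le i$ below an extension of $p$.

*Proof.* Take $N$ as above, containing also $j$ and a witness to the depth.

### Step 0. Placing a ladder

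A *configuration over $r$* is a point $e\in\kappa\setminus N$ together with fewer than $\theta$ conditions $q_t$ such that $q_t{\restriction}N=r$. Its *petal* is $\bigcup_t\operatorname{dom}(q_t\setminus r)$.

Suppose a configuration has a property expressible with parameters in $N$. Then for every set $C$ of size $<\kappa$ it has a *translate* avoiding $C$. By this we mean a point and conditions extending $r$, with the same property, whose point and petal avoid $C$. Otherwise elementarity gives a counterexample $C\in N$. But then $C\subset N$, and the original configuration avoids $C$.

For each $u<\kappa$, choose a suitable model of size $\theta$ containing $u,p,\dot h,M$, and in Step 1 also the ordinal $i$. Since $(\theta^+)^\theta<\kappa$, there are $\kappa$ of these models that form a Δ-system. Its root $K_*$ is suitable, and we may assume that their points $u$ lie outside $K_*$. A *model item* is such a point $u$ together with $K\setminus K_*$, where $K$ is its model. The point and petal of a translate also form an *item*.

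Given one or two configurations, build an increasing chain $(N_\zeta)_{\zeta<\kappa}$ of full models containing $N\cup K_*$, and place one item inside each $N_{\zeta+1}\setminus N_\zeta$. Place the items in consecutive groups. Each group consists of a model item followed by one translate of each configuration.

By (L2), there is a ladder with empty base, at some $\delta$, whose rungs are the point sets of some of these groups. Keep only those groups, and number them by $n<\omega$. Write $u_n,K_n$ for the point and the model of the $n$-th model item.

The items are pairwise disjoint and avoid $N\cup K_*$. Once $i\in N_\zeta$, row $i$ of the item placed at step $\zeta$ lies in the interval $[N_\zeta\cap\kappa,N_{\zeta+1}\cap\kappa)$. The intervals of the retained items converge to $\delta$. Hence, for every row $i$:

- **(P1)** A ladder other than the one at $\delta$ meets row $i$ of only finitely many items.
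- **(P2)** For almost all $\xi\in a_\delta$, the pair $(i,\xi)$ lies in no item except possibly the one whose point is $\xi$.

When we apply Lemma 4.2, $N^*$ is a suitable model containing all these data.

### Step 1. The successor case

**Claim.** Let $i\in N\cap j$, $e\in\kappa\setminus N$ and $m,z\in M$. Suppose $q_0,q_1\supset p$ have domain in $R_{i+1}$, have the same restriction to $R_i$, and satisfy
$$q_c(i,e)=c,\qquad q_c\Vdash\dot h(e)=m+cz.$$
Then $\dot g=\dot h+\dot x_iz$ has depth $\le i$ below $q_0{\restriction}N$.

Suppose not. By (D2), there are $e'\notin N$ and $s_0,s_1\supset q_0{\restriction}N$ that have the same restriction to $R_i$ and force distinct values $m'_0,m'_1$ of $\dot g(e')$. We may assume both are defined at $(i,e')$. Put $r=s_0{\restriction}N$, and replace $q_c$ by $q_c\cup r$.

Apply Step 0 to these two configurations. We get a ladder with rungs $\{u_n,e_n,e_n'\}$ and translates $q_c^n,s_c^n$. The petals of the $q_c^n$ lie in rows $\le i$.

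The function
$$r\cup\bigcup_n\big(q_0^n|i\ \cup\ s_0^n|i\big)$$
is admissible. Indeed, the ladder at $\delta$ is open in every row, since almost all $u_n$ are missing by (P2). By (P1), any other ladder that meets a row infinitely meets one of the constituent conditions infinitely, and so is settled.

Extend this function to a condition $w$ that is defined at every $(i,u_n)$, decides every $\dot g(u_n)=g_n$, and decides $\dot y_i(\delta)=y$.

Now take any bits $c'_n$. Choose $c_n$ so that
$$w(i,u_n)+c_n+s^n_{c_n'}(i,e_n')=y_n,$$
and form the function
$$w'=(w|i)\cup\bigcup_n\big((w{\restriction}K_n)\cup q^n_{c_n}\cup s^n_{c_n'}\big).$$
This is admissible as well. Ladders other than $\delta$ are handled as before. Below row $i$, the function equals $w$. In row $i$, the ladder at $\delta$ is settled. In each higher row it is open, because almost all $e_n$ are missing.

So $w'$ extends to a condition. By Lemma 4.1(3), that condition forces
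$$(d_\delta\dot h)_n=g_n+m+m'_{c_n'}+y_nz\quad\text{for all }n.$$
Choose $\psi$ with $\psi(m_0')\ne\psi(m_1')$. Choose the bits $c_n'$ recursively so that the predictor for $\psi$ fails at every $n$. Then an extension of $p$ forces $d_\delta\dot h\notin D$. This contradiction proves the Claim.

Suppose now that $j=i+1$. Pick $e\in\kappa\setminus N$. Choose $q_0\supset p$ that has $q_0(i,e)=0$ and decides $\dot h(e)$. Choose $q_1\supset q_0{\restriction}R_i$ that has $q_1(i,e)=1$ and decides $\dot h(e)$. Add $q_1{\restriction}R_i$ to $q_0$, and restrict both conditions to $R_j$. By (D1) the Claim applies, and the lemma follows in this case.

### Step 2. Preparing the limit case

Suppose $j$ is a limit ordinal. We will reach a contradiction. The Claim with $z=0$ and the minimality of $j$ give:

**(†)** If $i\in N\cap j$ and $e\notin N$, then no extension of $p$ with domain in $R_i$ decides $\dot h(e)$.

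We construct the following data:

- a regular $\lambda<\theta$ with guessing family $\mathcal B$;
- a nondecreasing sequence $(j_\alpha)_{\alpha<\lambda}$ whose supremum $j'\le j$ is not attained;
- a linear functional $\psi:M\to k$;
- a ladder as in Step 0, with rungs $\{u_n,e_n\}$ and with $K_n\cap j\subset j'$;
- conditions $q^n_\alpha\supset p$ in the $n$-th translate, for every $\alpha$ that occurs as $b(n)$ with $b\in\mathcal B$.

They will satisfy:

**(‡)** The conditions $q^n_\alpha$ and $q^n_\beta$ have the same rows below $\min(j_\alpha,j_\beta)$. Each $q^n_\alpha$ forces $\psi(\dot h(e_n))$ to be the parity of $\alpha$.

*Suppose $\operatorname{cf}j<\kappa$.* Let $\lambda=\operatorname{cf}j$, and take an increasing cofinal sequence $(j_\alpha)$ in $N$. Fix $e\notin N$ and an extension of $p$ that forces $\dot h(e)=m$. By (D1) and (†), its nonempty rows below $j$ are cofinal in $j$. So $\lambda<\theta$.

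For each $\alpha$, consider the conditions that contain $q'{\restriction}R_{j_\alpha}$ for some $q'$ forcing a value of $\dot h(e)$ other than $m$. By (†), they form a dense open set below our condition. By distributivity, choose $q$ in all these sets. Adding $q{\restriction}R_{j_\alpha}$ to a witness $q'$ gives a condition $q_\alpha$ with
$$q_\alpha{\restriction}R_{j_\alpha}=q{\restriction}R_{j_\alpha},\qquad q_\alpha\Vdash\dot h(e)=m_\alpha\ne m.$$

After passing to a cofinal subsequence, the vectors $m_\alpha-m$ are all equal or are linearly independent. So some $\psi$ takes the value $1$ on all of them. Replace $q_\alpha$ by $q$ where necessary to get the required parity. The thinned sequence $(j_\alpha)$ and $\psi$ lie in $N$ by closure. Apply Step 0 to this configuration.

*Suppose $\operatorname{cf}j\ge\kappa$.* Apply (D2) at some $i<j$ above $N\cap j$, and choose $\psi$ separating the two values. By the elementarity argument of Step 0, the translates of this pair can be required to have the same rows below any prescribed threshold less than $j$.

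When placing the items, take each threshold above all earlier thresholds and above $K\cap j$, where $K$ is the model of its group. Let $i_n$ be the threshold of the $n$-th retained group. Put $\lambda=\omega$ and $j_{2n}=j_{2n+1}=i_n$. Label that group's two conditions $q^n_{2n},q^n_{2n+1}$ according to parity.

### Step 3. Gluing

For a finite or infinite increasing sequence $s$ in $\lambda$, let $s^{[i]}$ be the initial segment consisting of the entries $\alpha$ with $j_\alpha\le i$. Take $\Omega=\mathcal B$, and define $b\sim_{i,\xi}b'$ by three rules:

1. If $(i,\xi)\in K_*$, the relation always holds.
2. If $(i,\xi)\in K_n\setminus K_*$ and $i<j'$, it holds when $(b|n)^{[i]}=(b'|n)^{[i]}$.
3. Otherwise it holds when $b^{[i]}=b'^{[i]}$.

Note that $b^{[i]}=b'^{[i]}$ implies $b\sim b'$ everywhere in rows $\le i$.

We check that this is a gluing. Fix $i$, and first consider a ladder at $\varepsilon\ne\delta$.

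- If $i,\varepsilon\in K_*$, there is only one copy, and $K_*$ witnesses (G2).
- Suppose $i<j'$, and that $i,\varepsilon$ lie in some $K_n$ but not both in $K_*$. Then almost all points of the ladder fall under rule 2, and the rest under rule 1. The copies are indexed by $(b|n)^{[i]}$ and are disjoint on a common tail. The model $K_n$ witnesses (G2).
- In all other cases, almost all points fall under rule 3, by (P1). The copies are indexed by $b^{[i]}$ and are disjoint on a common tail. The model $N^*$ witnesses (G2).

Now consider the ladder at $\delta$. The points $e_n$ fall under rule 3. So its copies are indexed by $s=b^{[i]}$, and (G2) holds.

If $i\notin K_*$ or $i\ge j'$, almost all $u_n$ also fall under rule 3, so the copies have disjoint tails. Otherwise, the copies $s$ and $s'$ share their point over $u_n$ exactly when $s|n=s'|n$. Here $s|n=s$ if $s$ has length less than $n$. A finite $s$ therefore shares no point once $n$ exceeds its length. The infinite $s$ are members of $\mathcal B$ with a common bound below $\lambda$, so (B2) applies to them.

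Finally, (L1) separates copies of different ladders. This proves (G1) and (G2).

Put $P^b=\bigcup_nq^n_{b(n)}$. The petals fall under rule 3, so by (‡) these functions define a family. It is admissible by (P1) and (P2), exactly as in Step 1. By Lemma 4.2, extend it so that each $P^b$ is a condition deciding every $\dot h(u_n)$.

By Lemma 4.1(3) and (D1), the value of $\dot h(u_n)$ is already decided by $P^b{\restriction}(K_n\cap R_j)$. We have $K_n\cap N\subset K_*$ and $K_n\cap j\subset j'$. So, by rules 1 and 2, this restriction depends only on $b|n$.

Consequently $b|n$ determines the value that $P^b$ forces for $\dot h(u_n)$, and also the first $n$ terms of $d_\delta\dot h$. Let $\varphi$ be the predictor for $\psi$. Using these forced values, define
$$c(b|n)=1+\psi(\dot h(u_n))+\varphi\big((d_\delta\dot h)|n\big),$$
and extend $c$ arbitrarily to $\lambda^{<\omega}$. Take $b$ as in (B1). By (‡), $P^b$ forces the predictor to fail at every $n$. Since $P^b\supset p$, this is the required contradiction. ∎

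## 6. Consistency of Principle U

**Proposition 6.1.** Under the assumptions of §4, some condition of some iteration forces (U1), and (U2) with $\mu=\theta$.

*Proof.* We first note a fact about depth $0$. There are fewer than $\kappa$ conditions with domain in a given set of size $<\kappa$. So if $\dot h$ has depth $0$ below $p$, some extension of $p$ forces $\dot h$ to be constant on a ground-model set of size $\kappa$. Apply (L2) to pairs from that set. For any prescribed finite $v$, we get a $\delta$ for which the extension forces
$$(d_\delta\dot h)_n=\sum_{\xi\in v}\dot h(\xi)\quad\text{for all }n.\tag{3}$$

*Every iteration forces (U2).* By distributivity we may assume that $M$, $D$ and the predictors are in the ground model. Suppose a condition forces that $\dot h$ is a counterexample. Choose an extension of it and a finite-dimensional $M'\subset M$ so as to minimize the depth of $\dot h\bmod M'$.

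If this depth were positive, Lemma 5.1 would let us lower it by adding one vector to $M'$. So it is $0$. Then (3) with $v=\emptyset$ puts $0$ in the image of $D$, a contradiction.

*Surjectivity in (U1).* Build an iteration of length $\kappa^+$ in which each $\dot y_i$ is forced to have no solution in the extension by $\mathbb P_i$. If this becomes impossible at some stage, then a condition at that stage forces $d$ to be onto. In that case we stop and work below that condition.

Otherwise use the usual bookkeeping, taking $\dot y_i$ to be the scheduled colouring whenever it is still unsolved. By the chain condition, every colouring appears at a stage below $\kappa^+$. Each such stage has at most $2^\kappa=\kappa^+$ nice names. So $d$ is forced to be onto.

*Injectivity in (U1).* We show that there are no iteration, ordinal $j$, condition $p$ and name $\dot h:\kappa\to k$ with all of these properties:

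- for each $i<j$, $\mathbb P_i$ forces that $\dot y_i$ has no solution;
- $p$ forces $\dot h\ne0$ and $d\dot h=0$;
- $\dot h$ has depth $\le j$ below $p$.

Take a counterexample with $j$ least, among all iterations. If $j=0$, extend $p$ to force $\dot h(\xi)=1$ for some $\xi$. Then (3) with $v=\{\xi\}$ gives a contradiction.

So $j>0$. Apply Lemma 5.1 with the predictable set $D=k^{(\omega)}$. It gives $j=i+1$, and $z=1$ by minimality. After extending $p$, the name $\dot g=\dot h+\dot x_i$ has depth $\le i$ and is forced to solve $\dot y_i$.

Form a longer iteration by appending a second copy of the rows $\ge i$. The names of the new rows are interpreted using the rows below $i$ and the new rows. Its conditions are exactly the pairs of old conditions with the same rows below $i$.

Let $\dot g'$ be the second copy of $\dot g$. Below $(p,p)$, the name $\dot g+\dot g'$ has depth $\le i$ and is forced to lie in $\ker d$. By minimality of $j$, it is forced to be zero.

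Hence two extensions of $p$ with the same rows below $i$ never force different values of $\dot g(\xi)$. So $p$ forces $\dot g$ to lie in the extension by $\mathbb P_i$. This contradicts the choice of $\dot y_i$. ∎

Recall that a forcing is *$\theta$-strategically closed* if, in the game of building a descending sequence, the player who moves at even and limit stages can keep the game going through all stages below $\theta$.

**Proposition 6.2.** Assume the hypotheses of §4 other than the existence of the ladder system. Then a $\theta$-strategically closed forcing adds a ladder system on $\kappa=\theta^{++}$ that satisfies (U1), and (U2) with $\mu=\theta$.

*Proof.* A condition of $\mathbb L$ consists of a height $\beta<\kappa$ and a ladder system on $\beta+1$ that admits pairwise disjoint tails. The order is end-extension.

A choice of disjoint tails extends to any stronger condition: shrink the new tails to lie above the old height. So the second player can maintain an increasing choice of tails. At limits that player takes the union, with no ladder at the top. Thus $\mathbb L$ is $\kappa$-strategically closed. It has size $\kappa$, so it preserves our hypotheses.

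The generic system satisfies (L1). For (L2), start with a condition of height above $v$. Take an $\omega$-chain in which each condition decides some $t_\zeta$ lying between its own height and the previous height. Put the resulting ladder on top of the union. It meets each earlier ladder finitely, so the earlier tails can be shrunk to avoid it. This gives a condition, and (L2) follows by density.

Follow $\mathbb L$ by the iteration $\dot{\mathbb P}$ of Proposition 6.1, below the condition given there. We describe a strategy for $\mathbb L*\dot{\mathbb P}$. The second player plays pairs $(s,\check p)$ and maintains an increasing choice of disjoint tails for $s$, such that:

- all rows of $p$ lie below the height of $s$;
- a row that meets a chosen tail contains that ladder.

To answer a move $(s',\dot p')$, work in an extension by $\mathbb L$ below $s'$. Choose a full $N^*$ containing $s'$ and $p'$. Extend the choice of tails to the ladders below $\beta=N^*\cap\kappa$. By Lemma 4.2, $p'$ has an extension that is tame for these tails. Strengthen $s'$ to decide these data and to have height at least $\beta$. Choose all further tails above $\beta$.

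At a limit stage below $\theta$, take unions. A ladder of the union that meets a row infinitely meets it in its tail, so it was settled at an earlier stage. Ladders added later meet each row finitely. So the union is a condition. ∎

*Proof of Theorem B.* Start in L. By cutting off at the first inaccessible cardinal, if there is one, assume there are no inaccessibles.

Every regular uncountable $\lambda$ then has a guessing family of size $\lambda$. Take Jensen's stationary set. At each of its points $\varepsilon$, choose an increasing cofinal $\omega$-sequence whose parities follow the function $\varepsilon^{<\omega}\to k$ guessed by $\diamondsuit$. This gives (B1). Non-reflection gives disjoint tails below each $\alpha<\lambda$, by the usual induction along a club avoiding the stationary set. This gives (B2).

Guessing families survive any $(\omega+1)$-strategically closed forcing. This is clear for (B2). For (B1), take a name $\dot c$ and any condition. Below that condition, build a tree of plays following the strategy, indexed by $\lambda^{<\omega}$, in which node $s$ decides $\dot c(s)$. Apply (B1) to the decided values, and take a lower bound along the resulting branch.

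Now iterate Proposition 6.2 through the ordinals, with inverse limits at all limit stages. At stage $\xi$ use $\theta_\xi=\nu^{++}$, where $\nu$ is an uncountable cardinal above the size of the preceding forcing and above all earlier $\kappa$'s. GCH still holds from $\nu$ upwards, no reals have been added, and the guessing families have survived. So the hypotheses hold at every stage.

By the standard factor lemma, the iteration from stage $\xi$ onwards is $\theta_\xi$-strategically closed [Cu, §7]. As the $\theta_\xi$ are unbounded, the class iteration preserves ZFC [F, Chapter 2].

The stages after $\xi$ add no $\kappa_\xi$-sequences. So the system added at stage $\xi$ retains (U1), and (U2) with $\mu=\theta_\xi$. Principle U therefore holds in the final model, and Theorem 3.1 applies. ∎

## 7. Proof of Theorem C

For a spectrum $Z$, let $h_Z=[-,Z]$, viewed as an additive functor on the countable homotopy category of finite spectra. We use three published results.

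1. **Christensen–Strickland** [CS]. Each $h_E$ has injective dimension at most one, and there is an exact sequence
$$0\to\operatorname{Ext}^1(h_{\Sigma Z},h_E)\to[Z,E]\to\operatorname{Hom}(h_Z,h_E)\to0.$$
2. **Šaroch–Trlifaj** [ST], extending Eklof–Trlifaj [ET]. Assume V = L. Let $B$ be a module such that $\mathcal C=\{M:\operatorname{Ext}^1(M,B)=0\}$ is closed under submodules. Then there is an infinite $\mu$ such that each member of $\mathcal C$ has a continuous filtration whose factors lie in $\mathcal C$ and have size $\le\mu$.
3. **Hill's lemma, with Eklof's lemma** [GT]. Over a countable ring, a module $M$ with such a filtration has a family $\mathcal H$ of submodules with the following properties. The family is closed under sums. Every subset of size $\le\mu$ lies in a member of size $\le\mu$. Both $N$ and $M/N$ lie in $\mathcal C$ for every $N\in\mathcal H$.

Results 2 and 3 apply to our functor category. Let $R$ be the countable ring $\bigoplus[C,C']$, with $C,C'$ ranging over a skeleton of finite spectra. Let $R^+$ be its unitalization. Functors are the $R^+$-modules with $MR=M$, and these are closed under submodules, quotients and extensions. The exact functor $M\mapsto MR$ has the exact right adjoint $h\mapsto\prod_Ch(C)$. Thus $B=\prod_Ch_E(C)$ satisfies $\operatorname{Ext}^*_{R^+}(M,B)=\operatorname{Ext}^*(MR,h_E)$, and has injective dimension at most one.

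Assume V = L. Replace $E$ by $\prod_{n\in\mathbb Z}\Sigma^nE$, which does not change the $E^*$-isomorphisms. By result 1, $E^*Z=0$ if and only if $h_Z\perp h_E$. Take $\mu$ from result 2.

Let $K_0\subset K_1$ be an $E^*$-isomorphism of simplicial sets or CW spectra, and let $M=h_{K_1/K_0}$. For a subcomplex $J\subset K_1$, put $M_J=h_{J/(J\cap K_0)}$. The assignment $J\mapsto M_J$ commutes with directed unions, and $|M_J|\le\mu$ when $|J|\le\mu$.

Starting from any given cell, construct subcomplexes $J_0\subset J_1\subset\cdots$ of size $\le\mu$ such that:

- the kernel of $M_{J_n}\to M$ dies in $M_{J_{n+1}}$;
- a member of $\mathcal H$ lies between the images of $M_{J_n}$ and $M_{J_{n+1}}$.

For $J=\bigcup_nJ_n$, the module $M_J$ embeds in $M$ as a member of $\mathcal H$. So $\operatorname{Ext}^1(M_J,h_E)=0$, and
$$\operatorname{Hom}(M_J,h_E)\cong\operatorname{Ext}^1(M/M_J,h_E)=0.$$
Thus $J\cap K_0\to J$ is an $E^*$-isomorphism.

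The $E^*$-isomorphisms are closed under homotopy pushouts and transfinite composition, and satisfy two-out-of-three. So we may replace $K_0$ by $K_0\cup J$ and repeat. This expresses $K_0\to K_1$ as a transfinite composite of pushouts of $E^*$-isomorphisms between complexes of size $\le\mu$. Up to isomorphism, these maps form a set. As in [B1, B2], localization at this set exists and is the $E^*$-localization. ∎
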